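\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{say}[thm]{}

\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}\newcommand{\cY}{\mathcal Y}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\Bbbk}\newcommand{\bv}{{\bf v}}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SU}{SU}

\begin{document}
\title[K-stability of moduli of vector bundles]{K-stability of moduli spaces of vector bundles over curves of large genus}
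\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a smooth complex projective curve and let $r\ge 2$. We prove that the moduli space of semistable rank $r$ vector bundles on $C$ with fixed determinant is K-stable as soon as the genus is large with respect to $r$. The curve and the degree are arbitrary.
\end{abstract}
\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\ge 2$ and let $L$ be a line bundle on it. By work of J.-M. Drezet and M. S. Narasimhan \cite{DN89}, the moduli space $X=\SU_C(r,L)$ of semistable bundles of rank $r$ and determinant $L$ is a Fano variety of Picard number one. C. Xu and Z. Zhuang \cite[Problem 9(1)]{XZ} pose the problem of showing that $X$ is K-stable for every $C$. K-stability implies that $X$ has a K\"ahler--Einstein metric, see \cite{LXZ22}.

For rank two and odd degree, K-stability was obtained by J. Keller \cite{Ke24} for a general curve, and by I. Cheltsov and J. Ross \cite{CR} for every curve of genus $g\ge 3$. Here we deal with arbitrary rank and degree (see Theorem \ref{inside}):

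\begin{thm}\label{main}
For each $r\ge 2$ there is an integer $g_0(r)$ with the following property. If $C$ is any smooth complex projective curve of genus $g\ge g_0(r)$ and $L$ is any line bundle on $C$, then $\SU_C(r,L)$ is K-stable.
\end{thm}

Some restriction is needed, since $\SU_C(2,\cO_C)=\mathbb P^3$ when $g=2$. We do not compute $g_0(r)$, and our method leaves the problem open for $g<g_0(r)$.

As in \cite{CR}, we use Zhuang's criterion \cite{Zh21} to restrict to valuations which are invariant under the $r$-torsion of the Jacobian. The rest of the argument is different. We add parabolic structures and reduce modulo $p$. The Frobenius direct image of a twist of $K^{(1-p)/2}$ then splits into tensor products of exterior powers of the universal bundle, taken at generic points of $C$, see Proposition \ref{structure}. This has two consequences. It gives a volume inequality for one particular polarization of the parabolic moduli space (Proposition \ref{levelone}). It also shows that in large genus the volume function of a valuation hardly depends on the parabolic weights (Proposition \ref{weights}), so that we can return to $X$.

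The splitting extends to this setting the description of the Frobenius direct image of the Steinberg line bundle on a flag variety \cite{An80,Ha80}. Its proof rests on a characteristic $p$ form of the differential equation satisfied by Hecke operators \cite{BD,EFK23}; compare \cite{BB07,BT}. Duality for Frobenius splittings has been used by Pande \cite{Pa} to study an analogue of the $\alpha$-invariant.

\medskip
\noindent{\bf Notation and conventions.} We fix $r\ge2$, assume $g\ge 3$, and put $G={\rm Pic}^0(C)[r]$. Ground fields are algebraically closed, of characteristic zero or $p>r$. Frobenius twists are marked by $(1)$, and obvious pull-backs are omitted. We write $\chi_i$ for the character of $\wedge^i\C^r$, and $\alpha$ for a root of $\SL_r$.

\section{Parabolic vector bundles}

\begin{say}{\bf The moduli stack.}\label{stack}
Let $D\subset C$ be a reduced divisor of degree $r^2$. Put $\omega=\omega_C(D)$ and $e=\deg\omega$. A \emph{parabolic bundle} is a chain $\cdots\subset E_i\subset E_{i+1}\subset\cdots$ of rank $r$ bundles with $E_{i+1}/E_i\simeq\cO_D$ and $E_{i+r}=E_i(D)$. Equivalently, it is a bundle $E=E_0$ with a full flag at each point of $D$. Those with an isomorphism $\det E\simeq L$ form a smooth irreducible stack $\cY=\cY_L$ of dimension
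\[
n=(r-1)(g-1)+\tfrac12 r(r-1)e .
\]
Let $K$ be its canonical bundle. Forgetting $E_i$ near $x\in D$ makes $\cY$ a $\mathbb P^1$-bundle, whose fibers we call \emph{lines} of type $(x,i)$, $i\in\Z/r$. The degree of $K$ on each line is $-2$. Any two points of $\cY$ are isomorphic over $C\setminus D$, compatibly with determinants, and the same holds \'etale locally in families \cite{DS95}. Hence any two points are joined by a chain of lines.

We choose parabolic weights which are a generic perturbation of very small equally spaced weights. The stable objects have a smooth projective moduli space $Y$, with a morphism $Y\to X$. Up to the scalar automorphisms $\mu_r$, it is an open substack of $\cY$ whose complement has codimension at least two. A bundle on $\cY$ is \emph{neutral} if $\mu_r$ acts trivially on it. It then descends to $Y$, with the same global sections.
\end{say}

\begin{say}{\bf Conformal blocks.}\label{blocks}
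In this paragraph we work over $\C$. A line bundle $\mu$ on $\cY$ is determined by its degrees on lines. The sum of the degrees at $x$ is independent of $x$ and is called the \emph{level} \cite{LS97}. We denote by $\rho$ the neutral line bundle with all degrees $1$, so that $2\rho=-K$. We denote by $\Lambda_0$ the line bundle of level one coming from the stack of vector bundles. Then $r\Lambda_0$ is neutral and $-K_X=2r\Lambda_0$.

Let $P_j$ be the finite set of line bundles of level $j$ with nonnegative degrees. The degrees of $\mu\in P_j$ on the lines of types $(x,1),\dots,(x,r-1)$ define a dominant weight $\mu_x$. Let $d_\mu$ be the product of the level $j$ quantum dimensions of the $\mu_x$, and let $d_i$ be that of $\wedge^i\C^r$. Note that $d_i\to\binom ri$ as $j\to\infty$.

Given $N=(N_1,\dots,N_{r-1})\in\Z_{\ge0}^{r-1}$, let $\cR_N$ be the bundle on $\cY\times C^{|N|}$ with fiber $\bigotimes_s\wedge^{i_s}E_{z_s}$, where each $i$ occurs $N_i$ times among the $i_s$. Let $B(\mu,N)$ be the space of sections of $\mu\otimes\cR_N$ over the generic point of $C^{|N|}$. It is zero unless $\mu\otimes\cR_N$ is neutral. It is a space of conformal blocks \cite{Pau96,LS97}, and we need three standard facts.
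\begin{enumerate}[(V1)]
\item Let $S_{0\kappa}$ be the entries of the level $j$ modular matrix. In the neutral case, the Verlinde formula \cite{Fa94} gives
\[
\left|\frac{\dim B(\mu,N)}{rS_{00}^{2-2g}\,d_\mu\, d^N}-1\right|\le \frac1r\sum_\kappa\Big(\frac{S_{00}}{S_{0\kappa}}\Big)^{2g-2}-1 ,\qquad d^N=\prod d_i^{N_i}.
\]
The right side tends to $0$ as $g\to\infty$, and so does its limit for $j\to\infty$ \cite{Wi91}.
\item In the neutral case with $j=1$, $B(\mu,N)$ has dimension $r^g$. It is an irreducible projective representation of $G$, since the commutator pairing in level one is nondegenerate \cite{BNR89} and is not changed by $\cR_N$.
\item For $x\in D$, the flag filters $\mu\otimes\wedge^iE_x$ by line bundles $\nu$. Those outside $P_j$ have negative degree on some line. The others satisfy $\sum d_\nu=d_\mu d_i$.
\end{enumerate}
\end{say}

\begin{say}{\bf The Hecke correspondence.}
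Let $\cH$ be the stack of points $z\in C$ together with inclusions $E_\bullet\subset E'_\bullet$, where $E_\bullet\in\cY$ and each $\tau_i=E_i'/E_i$ has length one and is supported at $z$. Let $\cY'\to C$ be the family with fibers $\cY_{L(z)}$, and let $K'$ be its relative canonical bundle. There are projective morphisms
\[
\cY\times C\xleftarrow{\ a\ }\cH\xrightarrow{\ b\ }\cY' .
\]
Over $C\setminus D$ they are $\mathbb P^{r-1}$-bundles. Near a point of $D$, each is locally pulled back from the toric morphism
\begin{equation}\label{toric}
\{(u_i,w_i)_{i\in\Z/r}\ :\ (u_i,w_i)\ne0\ \text{for all }i,\ w\neq0\}/\mathbb G_m^r\longrightarrow\mathbb A^1,\quad z=u_1\cdots u_r .
\end{equation}
For $b$, split $E'_\bullet$ locally into chains of rank one. Then $u_i$ is the map $\tau_{i-1}\to\tau_i$, and $w_i\in\tau_i$ is the image of the $i$-th generator. The case of $a$ is dual. Thus both maps are semistable. We denote by $\Omega_a,K_a$ and $T_b,K_b$ the relative \emph{logarithmic} bundles.

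\begin{Lemma}\label{hecke}
\begin{enumerate}
\item There is a canonical isomorphism $T_b\simeq\Omega_a\otimes\omega^{-1}$.
\item $R^sa_*\Omega_a^i=0$ for $s\neq i$, and $R^ia_*\Omega^i_a$ is freely generated by $h^i$ for $i<r$, where $h$ extends the hyperplane class.
\end{enumerate}
\end{Lemma}

\proof
Let $l_i=\tau_i\otimes\omega_C$ be the kernel of $E_{i,z}\to E'_{i,z}$. Away from $D$ we have $\Omega_a=\Hom(E_{0,z}/l_0,l_0)$ and $T_b=\Hom(E_{r-1,z}/l_{r-1},\tau_{r-1})$, which gives (1) there. At the generic point of a component lying over $x\in D$, we may renumber so that $\tau_0\simeq\dots\simeq\tau_{r-1}$, and both formulas remain valid. The map $E_{0,z}/l_0\to E_{r-1,z}/l_{r-1}$ vanishes on this component, where $E_0=E'_{r-1}(-x)$ near $x$. Its determinant vanishes to order $r-1$. So it is a local equation of $x$ times an isomorphism, and (1) follows.

For (2), let $B_i=\{w_i=0\}$ in \eqref{toric}. We have the Euler sequence $0\to\Omega_a\to\bigoplus\cO(-B_i)\to\cO\to0$. An intersection of fewer than $r$ of the $B_i$ is a model \eqref{toric} of smaller rank, so its structure sheaf has total direct image $\cO_{\mathbb A^1}$. Hence $\cO(-\sum_{i\in J}B_i)$ is acyclic for $0<|J|<r$. The exterior powers of the Euler sequence now give (2).
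\endproof

Since $a^*K\otimes K_a=b^*K'\otimes K_b$, we obtain
\begin{equation}\label{canonical}
a^*K\simeq b^*K'\otimes K_b^2\otimes\omega^{1-r}.
\end{equation}

\'Etale locally in $z$, choose an $r$-th root of $\cO_C(z-x_0)$, with $x_0\in D$ fixed. Twisting by its inverse identifies $\cY'$ with the constant family with fiber $\cY_{L(x_0)}$. Two such identifications differ by a locally constant automorphism. The logarithmic vector fields along the fibers of the local maps $\cH\to\cY_{L(x_0)}$ therefore form a global extension
\begin{equation}\label{G}
0\to T_b\to\cG\to\omega^{-1}\to0 .
\end{equation}
Its class in $R^1a_*\Omega_a$ is $\pm h$. Indeed, on the chart where $l_0$ is spanned by $e_1+\sum_{i>1}w_ie_i$, one lifts $\partial_z$ by keeping $E'$ fixed and keeping $e_2,\dots,e_r$ in $E$. This lift and the analogous one on the second chart differ by $\pm dw_2/w_2$.
\end{say}

\section{Frobenius direct images}

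\begin{say}{\bf The bundle $\cE$.}
In this section $(C,D,L)$ is defined over a field $\kk_0$ of characteristic $p$, with $p$ large in terms of $r$ and $g$. Put $m=2r^2e$, and extend scalars to a field $\kk$ over which we can choose points $y_1,\dots,y_m\in C$ algebraically independent over $\kk_0$. We set
\[
\cW=E_{y_1}\otimes\cdots\otimes E_{y_m},\qquad \cP=K^{(1-p)/2}\otimes\cW,\qquad \cE=F_*\cP,
\]
where $F:\cY\to\cY^{(1)}$ is the Frobenius morphism. Our goal is the following result.

\begin{Proposition}\label{structure}
The bundle $\cE$ is a direct sum of bundles ${\rm pr}_*(\cR_N^{(1)}\otimes T)$. In each summand, $T$ is a sheaf of finite length on $(C^{(1)})^{|N|}$, supported at one point whose coordinates are algebraically independent over $\kk_0$.
\end{Proposition}

\begin{Lemma}\label{free}
We have $R^iF_*\cP=0$ for $i>0$. The sheaf $\cE$ is locally free and is trivial on every line.
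\end{Lemma}

\proof
Let $\pi$ be one of the $\mathbb P^1$-fibrations of $\cY$. On its fibers $\cP$ is a sum of copies of $\cO(p-1)$, and $F_*\cO(p-1)$ is trivial. Factoring $F$ through the relative Frobenius of $\pi$, we see that each coherent sheaf $R^iF_*\cP$ is a pull-back under $\pi^{(1)}$. Its fiber dimension is therefore constant along chains of lines, so it is locally free. Finally, $F$ is finite over $Y$.
\endproof
\end{say}

\begin{say}{\bf The Gauss--Manin connection.}
Let $\cW'$ and $\cP'$ be the analogues of $\cW$ and $\cP$ on $\cY'$. Choose a line bundle $\eta$ on $C$ with $\eta^r\simeq\cO_C(\sum y_i)$. Under the local trivializations of $\cY'$, the bundle $\cP'\otimes\eta^{-1}$ is constant, with locally constant transition maps. By Lemma \ref{free} and \'etale descent, its fiberwise Frobenius direct image comes from a vector bundle $\cE'$ on $\cY'^{(1)}$. Also, $b^*\cP'\otimes\eta^{-1}\otimes K_b^{-p}$ has a canonical flat connection along $\cG$.

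Let $\cK$ be its logarithmic de Rham complex along $b$, placed in degrees $1-r,\dots,0$. By \eqref{canonical} and Lemma \ref{hecke},
\[
\cK^{-i}=a^*K^{(1-p)/2}\otimes\cW'\otimes\Omega^i_a\otimes\ell\otimes\omega^{-i},\qquad \ell=\omega^{-(r-1)(p-1)/2}\otimes\eta^{-1}.
\]
We restrict to the part of $\cH$ over $Y$, so as to work with schemes, and regard $\cK$ as a complex of coherent sheaves on $\cH^{(1)}\times_{C^{(1)}}C$. Then
\[
\cF=R^0a_*\cK
\]
is a sheaf on $Y^{(1)}\times C$. It has an $\cO_{Y^{(1)}}$-linear Gauss--Manin connection $\nabla:\cF\to\cF\otimes\omega$. The inclusion $\cW\subset\cW'$ in degree zero gives a map $\iota:\cE\boxtimes\ell\to\cF$.

\begin{Lemma}\label{oper}
There are a commutative subalgebra $\cA\subset\End\cE$ and a locally free $\cA\otimes\cO_C$-module $V_\cA$ of rank $r$, with a logarithmic connection, such that $\cF=\cE\otimes_\cA V_\cA$. The map $\iota$ comes from a map $\ell\to V_\cA$, whose Wronskian $\iota\wedge\nabla\iota\wedge\dots\wedge\nabla^{r-1}\iota$ has divisor $\sum y_i$.
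\end{Lemma}

\proof
The quotient $\cW'/\cW$ is supported over the points $y_i$. There it is a sum of copies of $\cO(-1)$ on the fibers of $a$. On $\mathbb P^{r-1}$ the bundle $\Omega^i(-1)$ is acyclic for $i<r-1$, and for $i=r-1$ it has only top cohomology, of dimension $r$. By Lemma \ref{hecke}, it follows that $Ra_*(\cW'\otimes\Omega_a^i)$ is $\cW[-i]$ for $i<r-1$. For $i=r-1$ it is a sheaf in degree $r-1$, containing $\cW$ with a quotient of full rank over each $y_i$. By duality this sheaf has constant fiber dimension, since $E'^*_z$ has $r$ sections on a fiber of $a$. Hence it is $\cW(\sum y_i)$.

The naive filtration of $\cK$ therefore filters $\cF$ with quotients $\cE\boxtimes\ell\omega^{-i}$, $0\le i<r$, the last one twisted by $\cO_C(\sum y_i)$. By Griffiths transversality, $\nabla$ acts on the quotients by cup product with the class $\pm h$ of \eqref{G}. So away from the $y_i$ the maps $\iota,\dots,\nabla^{r-1}\iota$ locally identify $\cF$ with $\cE^{\oplus r}$, and
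\begin{equation}\label{ode}
\nabla^r\iota=\sum_{i<r}\nabla^i\iota\circ q_i(z),\qquad q_i\in\End\cE\otimes\cO_C .
\end{equation}
Let $\cA$ be the algebra generated by the values of the $q_i$. At a point $y_i$, with local parameter $z$, a local basis is obtained on replacing $\nabla^{r-1}\iota$ by $z^{-1}(\nabla^{r-1}\iota-\sum_{s<r-1}\nabla^s\iota\circ c_s)$, for suitable $c_s\in\End\cE$. Differentiation shows that $-c_s$ is the residue of $q_s$, so $c_s\in\cA$. These local bases define $V_\cA$.

It remains to prove that $\cA$ is commutative. Over pairs $z\ne z'$ outside $D$ and the $y_i$, repeat the construction on $\cH\times_\cY\cH$, using the sum $E''$ of the two modifications in place of $E'$. The fibers are now products of two projective spaces. We get a bundle with an integrable connection in $(z,z')$, and a map $\iota_2$ such that the $\nabla_z^i\nabla_{z'}^s\iota_2$, $0\le i,s<r$, identify it with $\cE^{\oplus r^2}$.

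Let $E'$ be the modification at $z$, and apply \eqref{canonical} to $E'\subset E''$. This maps the complex $\cK$ of the first factor to the row of degree zero of the new double complex. The map is compatible with differentiation in $z$, which keeps $E'$ and $E''$ fixed. Thus $\iota_2$ satisfies \eqref{ode} in $z$, and likewise in $z'$. The two resulting descriptions of $\iota_2$ agree up to sign, because both come from Lemma \ref{hecke}(1) and from computing the canonical bundle of $\cH\times_\cY\cH$ through its projections to $E$ and $E''$. Expanding $\nabla_z^r\nabla_{z'}^r\iota_2$ in the two possible orders gives $q_i(z)q_s(z')=q_s(z')q_i(z)$.
\endproof

Let $\psi$ be the $p$-curvature of $\nabla$. The computation in the next proof is that of Katz \cite[Section 3]{Ka72}.

\begin{Lemma}\label{katz}
The residues of $\nabla$ and the $p$-curvature $\psi$ are nilpotent. Locally over $C\setminus D$, the endomorphism $a^*\psi^{r-1}$ of $a^*\cF$ factors through $b^*\cE'$.
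\end{Lemma}

\proof
By the logarithmic Cartier isomorphism \cite[Theorem 4.12]{Kat89} and Lemma \ref{free}, the cohomology sheaf of $\cK$ in degree $-i$ is the pull-back of the bundle $b^*\cE'\otimes\wedge^iT_b$ on $\cH^{(1)}$. The terms of the resulting spectral sequence are Frobenius pull-backs in the variable $z$, with their canonical connections, and the differentials are horizontal. This proves the first assertion.

We now work over an affine open subset of $Y^{(1)}\times(C\setminus D)$ with a coordinate $z$. Put $\cF_i=R^0a_*\tau_{\le-i}\cK$, and let $u\mapsto\bar u$ be the edge map from $\cF_i$ to $R^ia_*(b^*\cE'\otimes\wedge^iT_b)$. We claim that $\psi(u)$ is the image of some $u'\in\cF_{i+1}$ with $\bar u'=\pm h\cup\bar u$.

By Cartier descent the image of the edge map is generated by horizontal sections, so we may assume that $\bar u$ is horizontal. Represent $u$ by a \v Cech cocycle whose leading component consists of closed forms with horizontal classes. Lift these to closed forms along $\cG$, and lift the other components arbitrarily. The total differential of this lift is $dz\wedge u_1$, where $u_1\in\cF_{i+1}$ maps to $\nabla u$. Under the Cartier isomorphism for $\cG$, the leading component of $dz\wedge u_1$ becomes the coboundary of $\bar u$ for the exterior power of the dual of \eqref{G}. That coboundary is $\pm h\cup\bar u$. The Cartier operator in $z$ is $-\partial_z^{p-1}$, so $u'=\nabla^{p-1}u_1$ proves the claim.

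Up to sign, $\psi^{r-1}$ is therefore the composition
\[
\cF\longrightarrow a_*b^*\cE'\xrightarrow{\ h^{r-1}\ }R^{r-1}a_*(b^*\cE'\otimes K_a)\longrightarrow\cF .
\]
By adjunction and Serre duality, the outer arrows correspond to maps $a^*\cF\to b^*\cE'\to a^*\cF$. Their composition is $\pm a^*\psi^{r-1}$.
\endproof

By Hartogs' theorem, this factorization extends from $Y$ to the whole of $\cY$.
\end{say}

\begin{say}{\bf Spikes.}
Each character $\sigma:\cA\to\kk$ gives a rank $r$ logarithmic connection $V_\sigma$ with a line subbundle $\ell$. Its residues are nilpotent companion matrices, hence regular nilpotent. At a point of $D$ the $p$-curvature is minus the residue, so $\psi^{r-1}$ does not vanish there. Borrowing a term from \cite{Mo99}, we call the zeros of $\psi^{r-1}$ the \emph{spikes} of $\sigma$.

\begin{Lemma}\label{spikes}
The map $\psi^{r-1}$ vanishes to order exactly $p$ at each spike of $\sigma$, and the spikes of $\sigma$ are algebraically independent over $\kk_0$.
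\end{Lemma}

\proof
We first show that ${\rm H}^1(\ell^{-1}\otimes V_\sigma)=0$. By Lemma \ref{oper}, $\det V_\sigma=\omega^{-pr(r-1)/2}$, so $V_\sigma$ has slope $s=-p(r-1)e/2$. The bundle is filtered by line bundles whose degrees differ from $s$ by amounts bounded independently of $p$. So $\deg U-s\,{\rm rk}\,U$ is bounded above independently of $p$, for all subbundles $U$. If $U$ is horizontal, its residues are nilpotent and $p$ divides $\deg U$. In that case $\deg U-s\,{\rm rk}\,U\in\frac p2\Z$ is nonpositive.

No proper term of the Harder--Narasimhan filtration is therefore horizontal, and consecutive slopes differ by at most $e$. Since $\deg\ell=s+(r-1)e/2-m/r$, all slopes of $\ell^{-1}\otimes V_\sigma$ are at least $m/r-3(r-1)e/2>2g-2$. This gives the vanishing. The space of line subbundles of $V_\sigma$ is thus smooth at $\ell$, of dimension $\chi(\ell^{-1}\otimes V_\sigma/\ell)=m-n$.

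A logarithmic connection of rank less than $p$ with nilpotent residues and nilpotent $p$-curvature is the inverse Cartier transform of a nilpotent logarithmic Higgs bundle $(H,\theta)$ on $C^{(1)}$. Locally its $p$-curvature is $\pm F^*\theta$, and the transform is given by formulas which apply in families. See \cite{OV07,Sch} and \cite[Appendix]{LSYZ19}. In our case $\det H$ lies in a finite set. The kernels of the powers of $\theta$ form a full flag, with quotients $H_1,\dots,H_r$. Let $\Delta_i$ be the divisor of $\theta:H_{i+1}\to H_i\otimes\omega$, and put $\Delta=\sum\Delta_i$. Then $\psi^{r-1}$ has divisor $F^*\Delta$.

We count parameters as in \cite{La88}. The $\Delta_i$ determine the graded Higgs bundle up to finite ambiguity. Let $\mathfrak n$ be the bundle of endomorphisms lowering the flag. Deformations with fixed graded object are governed by the complex
\[
{\rm ad}\,\theta:\mathfrak n\to[\mathfrak n,\mathfrak n]\otimes\omega .
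\]
This map is generically surjective. So the deformations form a smooth stack, of dimension
\[
-\chi(\mathfrak n)+\chi([\mathfrak n,\mathfrak n]\otimes\omega)=\sum_i(e-\deg\Delta_i+g-1)+\tbinom{r-1}2e=n-\deg\Delta .
\]
Suppose that $(\Delta_i)$ lies in a proper closed subset, defined over $\kk_0$, of the product of symmetric powers of $C^{(1)}$. Then $(H,\theta,\ell)$ belongs to a $\kk_0$-stack of dimension at most $(n-1)+(m-n)=m-1$. Its stabilizers are finite, because $\ell$ generically generates the connection. But the Wronskian divisor $\sum y_i$ has transcendence degree $m$, a contradiction.
\endproof
\end{say}

\begin{say}{\bf Proof of Proposition \ref{structure}.}
We work on $C^{(1)}$ and $\cY^{(1)}$, and omit the superscript. Let $S\subset C\setminus D$ be a nonempty finite set containing all spikes of all characters. At $z\notin S\cup D$, the matrix entries of $\psi^{r-1}$ generate the unit ideal of $\cA$. By Lemma \ref{katz}, $a^*\cE$ is then a summand of a sum of copies of $b^*\cE'$ over $z$. So it is trivial on the fibers of $b$ over $z$.

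\emph{Transport.} Pull $\cE$ back to a product of affine flag varieties at points outside $S$. By the above and Lemma \ref{free}, it is trivial on all the lines attached to simple roots. By induction it is trivial on Bott--Samelson varieties. It is then trivial on Schubert varieties, since these are normal \cite{Fa03}. Consequently, a rational isomorphism $\varphi$ between two points of $\cY$, which preserves determinants and is invertible along $S$, induces an isomorphism $\varphi_*$ between the fibers of $\cE$. This construction is multiplicative and commutes with $\End\cE$. It is algebraic in families whose poles lie in $D$.

Fix $E^0\in\cY$ and trivialize it near $S$. Then $\SL_r(\cO_{C,S})$ acts on the fiber $M$ of $\cE$ at $E^0$. Since $\cO(C\setminus D)$ has infinite dimension, some nontrivial elementary matrix acts trivially. Conjugating it by diagonal and permutation matrices, we find a nonzero ideal $I$ in the radical of $\cO_{C,S}$ whose elementary matrices all act trivially. Their normal closure is the congruence subgroup of $I$. So the action factors through
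\[
\Gamma=\SL_r(\cO_{C,S}/I).
\]
It is algebraic on root subgroups, hence on the big cell, hence on $\Gamma$. Using isomorphisms with $E^0$ over $C\setminus D$, we see that $\cE$ is the bundle associated with $M$ and the $\Gamma$-torsor of trivializations of $E/IE$.

\emph{Composition factors.} On a composition factor of $M$ under $\cA$ and $\Gamma$, the algebra acts by a character $\sigma$. The group acts by $\bigotimes_{w\in S}L(\lambda_w)$, where $L(\lambda)$ is the simple $\SL_r$-module of highest weight $\lambda$. Fix $w\in S$, with local parameter $t$. For $z$ near $w$ choose a family $E'(z)$ and two disjoint sections $E^1(z),E^2(z)$ of the fibers of $b$ over it. Identify both sections with $E^0$ over $C\setminus D$.

For $z\ne w$, the rational isomorphism $E^1(z)\dashrightarrow E^2(z)$ becomes an element $\gamma_z\in\Gamma$. It acts on $M$ by parallel transport along the fiber of $b$. Let $f$ be a matrix entry of $\psi^{r-1}$. By Lemma \ref{katz}, $f$ factors through a bundle which is constant along this fiber. Hence $\gamma_z\circ f(z)$ stays regular as $z\to w$. By Lemma \ref{spikes}, $\gamma_z$ has at most a simple pole in $t$ on our composition factor, and no pole unless $w$ is a spike of $\sigma$.

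On the other hand, the value of $\gamma_z$ at $w$ is ${\rm diag}(t,t^{-1},1,\dots,1)$, up to regular invertible factors. Its values at the other points of $S$ are regular and invertible. So the order of the pole is the pairing of $\lambda_w$ with the highest coroot. We conclude that $L(\lambda_w)$ is an exterior power $\wedge^{i_w}\kk^r$, which is trivial unless $w$ is a spike of $\sigma$.

\emph{Summands.} Decompose $M$ under the central subgroup $\mu_r^S\subset\Gamma$. In each summand all composition factors have the same $(i_w)$. By Lemma \ref{spikes}, the points with $i_w\ne0$ are algebraically independent. The other factors of $\Gamma$ are perfect and act unipotently, hence trivially. Under the constant subgroups $\SL_r$, the summand is $\bigotimes\wedge^{i_w}\kk^r\otimes T$ for a vector space $T$.

For weight reasons, the root element $x_\alpha(f)$ at $w$ acts by $1+e_\alpha(f)$, where $e_\alpha(f)$ is linear in $f$ and raises weights by $\alpha$. The Weyl group is transitive on ordered pairs of weights of $\wedge^{i_w}\kk^r$ which differ by a root. So $e_\alpha(f)=e_\alpha\otimes\phi_w(f)$ for a single linear map $\phi_w:\cO_{C,w}\to\End T$. The relation $[e_\alpha(f),e_{-\alpha}(f')]=[e_\alpha(ff'),e_{-\alpha}(1)]$ shows that $\phi_w$ is a ring homomorphism. The various $\phi_w$ commute, and make $T$ the required sheaf. \qed
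\end{say}

\begin{say}{\bf Multiplicities.}
Let $c_p(N)$ be the sum of the lengths of the sheaves $T$ which accompany $\cR_N$ in Proposition \ref{structure}. On the Cartan subalgebra of $\mathfrak{sl}_r(\C)$ put
\[
\Phi(\xi)=\prod_{\alpha>0}\frac{\sinh(\alpha(\xi)/2)}{\alpha(\xi)/2}.
\]

\begin{Lemma}\label{mult}
The support of $c_p$ is bounded independently of $p$. As $p\to\infty$, $c_p(N)/r^mp^n$ converges to a number $c(N)\ge0$, and
\begin{equation}\label{gen}
\sum_Nc(N)\prod_i\chi_i(e^\xi)^{N_i}=\sum_{\nu}\Phi(\xi+2\pi i\nu)^e ,
\end{equation}
where $\nu$ runs over the coweight lattice.
\end{Lemma}

\proof
Take a sum of general parabolic line bundles of almost equal degrees, so that its automorphism group is the maximal torus. The fiber of $\cE$ at this point is the space of invariants, under the Frobenius kernel of the torus, in $\cP\otimes\kk[x_s]/(x_s^p)$. Here the $x_s$ are coordinates on the deformation space. There are $(r-1)g$ of weight zero, and $e$ of weight $\pm\alpha$ for each $\alpha>0$. The character of the fiber at $e^\xi$ is therefore
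\[
p^{(r-1)(g-1)}\sum_{\nu\bmod p}\chi_1(e^{\xi_\nu/p})^m\prod_{\alpha>0}\Big(\frac{\sinh(\alpha(\xi_\nu)/2)}{\sinh(\alpha(\xi_\nu)/2p)}\Big)^e,\qquad \xi_\nu=\xi+2\pi i\nu .
\]
Its weights are bounded. By Proposition \ref{structure} it also equals $\sum c_p(N)\prod\chi_i^{N_i}$, and these monomials are linearly independent. We conclude by dominated convergence.
\endproof

Note that $c(N)$ depends only on $r$ and $g$, and vanishes unless $\cR_N$ is neutral. Let $\epsilon_1,\dots,\epsilon_{r-1}$ be the standard basis of $\Z^{r-1}$.

\begin{Lemma}\label{clt}
Fix an integer $k\geq 0$, and fix $x\in\mathbb R^{r-1}$ sufficiently close to $x^0=\big(\binom ri\big)_i$, independently of $k$. Let $N$ be random, with law proportional to $c(N)x^N$. Then
\[
\mathbb E\big[f(N-k\epsilon_1)-f(N)\big]\longrightarrow0\qquad(g\to\infty),
\]
uniformly over all $f:\Z^{r-1}\to[0,2]$ which are nonincreasing in each variable.
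\end{Lemma}

\proof
Near $\xi=0$, the symmetric function $\Phi$ is a holomorphic function of $x=(\chi_i(e^\xi))_i$. The terms of \eqref{gen} with $\nu\ne0$ vanish at $\xi=0$, and their sum converges absolutely for exponent $2$. On a fixed complex neighborhood of $x^0$ we thus have, uniformly,
\begin{equation}\label{power}
\sum c(N)x^N=\Phi(x)^e\,(1+o(1)).
\end{equation}
Taking characteristic functions, as in \cite{Hw98}, we see that $N/\sqrt e$ converges in law after centering. The limit is a Gaussian, whose covariance is the Hessian of $\log\Phi$ in the variables $\log x_i$.

We claim that this Hessian is nondegenerate at $x^0$, hence nearby. Otherwise, for some real vector $\gamma\ne0$, the function $l(u)=\log\Phi(x^0e^{u\gamma})$ has $l''(0)=0$. Since $c(N)\ge0$, \eqref{power} gives ${\rm Re}\,l(u)\le l({\rm Re}\,u)$. A first nonlinear term $au^s$ with $s\ge3$ would contradict this at a small nonreal $u$ with $au^s>0$, as in Marcinkiewicz's theorem. So $l$ is linear.

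We may assume that some $\gamma_i$ is positive. Continue analytically to large real $u$. The eigenvalues of $e^\xi$ are algebraic functions of the $e^{u\gamma_i}$, and every nonzero such function is asymptotic to some $Ce^{\kappa u}$. The eigenvalues do not all have the same exponent $\kappa$, since their product is $1$ and some $\chi_i$ is unbounded. A factor of $\Phi$ is asymptotic to some $Ce^{\kappa u}$ if the two eigenvalues involved have the same exponent, and to some $Ce^{\kappa u}/u$ otherwise. So $\Phi$ is not an exponential in $u$. This proves the claim.

Extend $f$ to $\mathbb R^{r-1}$ by taking integer parts, and fix $\delta>0$. For large $g$ we can couple $N$ with a Gaussian vector $N'$, of covariance $e$ times the Hessian, so that $|N-N'|\le\delta\sqrt e$ with probability at least $1-\delta$. On this event
\[
f(N-k\epsilon_1)-f(N)\le f(N'-2\delta\sqrt e\,{\bf 1})-f(N'+\delta\sqrt e\,{\bf 1}),
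\]
where ${\bf 1}=\sum\epsilon_i$. The laws of these two translates of $N'$ differ by $O(\delta)$ in total variation.
\endproof
\end{say}

\section{K-stability of the moduli space $\SU_C(r,L)$}

We return to the complex numbers. Let $v$ be the valuation of a $G$-invariant prime divisor over $X$, and let $A$ be its log discrepancy. Let $\varphi_X(t)$ be the limit, as $k\to\infty$, of the proportion
\[
\dim\{s\in{\rm H}^0(X,k\Lambda_0):v(s)\ge kt\}\,/\,h^0(X,k\Lambda_0).
\]
This is a log-concave function of $t$. The expected vanishing order of $-K_X$ is $S(v)=2r\int_0^\infty\varphi_X(t)\,dt$, and we have to compare it with $A$.

\begin{say}{\bf Lifting the valuation.}

\begin{Lemma}\label{theta}
Let $E$ be semistable of rank $r$. There are a bundle $E'$, obtained from $E$ by fewer than $r^2$ general modifications of length one at general points, and a line bundle $\xi$, such that $E'\otimes\xi$ has no cohomology.
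\end{Lemma}

\proof
For $\xi$ general of degree $k$, put $f(k)=h^0(E\otimes\xi)$. Let $U(\xi)\subset E$ be the subbundle generically spanned by these sections, and let $r_k$ be its rank. Then $f(k)-f(k-1)=r_k\ge r_{k-1}$.

Suppose that $\chi(E\otimes\xi)\le0$, and that $r_k=r$ or $r_k=r_{k-1}>0$. Then $U(\xi)=U(\xi(z'-z))$ for general $z,z'$, so $U=U(\xi)$ does not depend on $\xi$. From degree $k$ on, the generic value of $h^0(U\otimes\xi)$ increases by ${\rm rk}\,U$ at each step. Hence $h^1(U\otimes\xi)=0$. By semistability $f(k)=\chi(U\otimes\xi)\le0$, which is absurd.

It follows that $h^0(E\otimes\xi)\le r(r-1)/2$ when $-r<\chi(E\otimes\xi)\le0$. Thus $h^0+h^1<r^2$. Each general modification in the appropriate direction lowers this sum by one.
\endproof

By semistable reduction, $v$ is induced by a family of semistable bundles over a finite extension of its valuation ring. Let $E$ be the special fiber. We choose $D$ so that the modifications of Lemma \ref{theta} can be made at points of $D$. The generic point of the special fiber of the associated flag bundle defines a multiple $\tilde v$ of a divisorial valuation of $\C(Y)$, extending $v$.

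The bundle $E$ with generic flags is parabolically stable. Indeed, its subbundles of rank $k$ and of the same slope form a family of dimension at most $k(r-k)$. By Kleiman transversality their Schubert codimensions $c_x$ satisfy $\sum c_x\le k(r-k)$, whence $\sum_{x\in D}(c_x-k(r-k)/2)<0$. So our flag bundle maps to $Y$ near the point defining $\tilde v$. Since it is smooth over the valuation ring, and $K_Y-K_X$ pulls back to its relative canonical class, $\tilde v$ has log discrepancy $A$ on $Y$.

The modifications of Lemma \ref{theta} can be read off from the flags. The inverse determinant of cohomology of $E'\otimes\xi$ is thus a neutral line bundle $\Lambda\in P_1$. It has a section which does not vanish identically on the center of $\tilde v$.

Let $\bv$ be the minimum of the $G$-translates of $\tilde v$. It agrees with $v$ on sections coming from $X$. Let $Z\subset Y$ be the union of the centers of these translates, and put $\mathfrak a_t=\{\bv\ge t\}\subset\cO_Y$. For a big $\Q$-line bundle $\lambda$ on $Y$ we set
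\[
\varphi(\lambda,t)=\lim_k\ h^0(k\lambda\otimes\mathfrak a_{kt})/h^0(k\lambda).
\]
Then $\varphi(q\lambda,qt)=\varphi(\lambda,t)$, and $\varphi=1$ for $t\le0$. We write $\beta_t(\mu,N)$ for the dimension of the subspace $\{\bv\ge t\}$ of $B(\mu,N)$.
\end{say}

\begin{say}{\bf Reduction modulo $p$.}
We spread these data out over a finitely generated ring. We choose a sequence of closed points of its spectrum which meets each proper closed subset only finitely often, and let $\kk_0$ run over the algebraic closures of their residue fields. Limits as $p\to\infty$ are taken along this sequence.

\begin{Lemma}\label{reduction}
Let $\mu\in P_j$ be neutral. Then $h^0(\cP\otimes\mu^p\otimes\mathfrak a_{pt})/h^0(\cP\otimes\mu^p)$ tends to $\varphi(\rho+\mu,t)$. The same holds with $\cW^*$ in place of $\cW$.
\end{Lemma}

\proof
Pass to a smooth projective model on which the translates of $\tilde v$ are divisors. The bundles $\cW$ and $\cW^*$ lie between sums of $r^m$ copies of two fixed line bundles. By continuity of the volume, it suffices to show that $n!\,h^0(lB)/l^n\to\vol(B)$ for a big divisor $B$, when $l$ and $p$ both tend to infinity. Here the volume is computed in characteristic zero. The lower bound is semicontinuity.

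For the upper bound we use asymptotic test ideals, see \cite{Mu13}. There is a very ample $H$, independent of $p$ and $k$, such that $\tau(\|kB\|)\otimes\cO(kB+H)$ is globally generated. The base ideal of $|lkB|$ is contained in $\tau(\|kB\|)^l$, hence in the $l$-th power of the base ideal of $|kB+H|$. For fixed $k$ and large $p$, this last ideal is the reduction of the one in characteristic zero. If $M$ is the moving part of $|kB+H|$ on its blow-up, then
\[
h^0(lkB)\le h^0(lM)\le \vol(kB+H)\,l^n/n!+O(l^{n-1}),
\]
uniformly in $p$. Now let $k\to\infty$.
\endproof

For the trace map $\Tr:F_*K^{1-p}\to\cO$, a computation at the generic point of the divisor defining $\tilde v$ gives
\begin{equation}\label{trace}
p\,\tilde v(\Tr u)\ge\tilde v(u)-(p-1)A .
\end{equation}
The same holds for the translates of $\tilde v$.

\begin{Proposition}\label{sandwich}
For neutral $\mu\in P_j$ and all $t$, we have
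\[
\varphi(\rho+\mu,t+A)\ \le\ \frac{\sum_Nc(N)\beta_t(\mu,N)}{\sum_Nc(N)\beta_0(\mu,N)}\ \le\ \varphi(\rho+\mu,t).
\]
\end{Proposition}

\proof
In local coordinates write $u=\sum f_s^px^s$, with $0\le s_i<p$. Then $f_s=\Tr(ux^{p-1-s})$. So \eqref{trace} gives
\[
{\rm H}^0(\cP\otimes\mu^p\otimes\mathfrak a_{p(t+A)})\subset{\rm H}^0(\cE\otimes\mu\otimes\mathfrak a_t)\subset{\rm H}^0(\cP\otimes\mu^p\otimes\mathfrak a_{pt}).
\]
The direct images of $\mu\otimes\cR_N\otimes\mathfrak a_t$ on $C^{|N|}$ are locally free over a dense open set defined over $\kk_0$. This set contains the supports of the sheaves $T$ of Proposition \ref{structure}. Only finitely many $N$ occur, so for large $p$ the middle space has dimension $\sum c_p(N)\beta_t(\mu,N)$. We conclude by Lemmas \ref{mult} and \ref{reduction}.
\endproof
\end{say}

\begin{say}{\bf Level one.}
The next result is where the group $G$ is used.

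\begin{Proposition}\label{levelone}
If $t,t'\ge0$ and $t+t'>A$, then $\varphi(\rho+\Lambda,t)+\varphi(\rho+\Lambda,t')\le1$. In particular $\varphi(\rho+\Lambda,t)=0$ for $t>A$, and $\int_0^\infty\varphi(\rho+\Lambda,t)\,dt\le A/2$.
\end{Proposition}

\proof
Suppose that $\cR_N$ is neutral. Contraction pairs $B(\Lambda,N)$ with the analogous space for $\cR_N^*$, and takes values in sections of $\Lambda^2$. We claim that this pairing does not vanish identically on $Z$. For $N=0$ this holds by the choice of $\Lambda$.

In general, let two of the points come together at a point $z$. Exactly one irreducible summand of $\wedge^iE_z\otimes\wedge^{i'}E_z$ is an exterior power. The other summands contribute no sections in level one, since after adding a flag at $z$ they come from line bundles of negative degree on the lines of type $(z,0)$. By (V2) the dimension does not jump. So the pairing specializes to the one with fewer points, and the claim follows by induction. It remains true modulo large $p$ for the finitely many $N$ which occur.

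By duality for $F$, we have $\cE^*=F_*(K^{(1-p)/2}\otimes\cW^*)$. Put $V={\rm H}^0(\cE\otimes\Lambda)$ and $V'={\rm H}^0(\cE^*\otimes\Lambda)$. These spaces have the same dimension, by Proposition \ref{structure} and (V2). For $U\subset V$, let $U^\perp\subset V'$ consist of the sections whose contraction with all of $U$ vanishes on $Z$. We claim that
\begin{equation}\label{perp}
\dim U+\dim U^\perp\le\dim V .
\end{equation}

The left side is a supermodular function of $U$, so it has a unique largest maximizer, and we take $U$ to be this one. It is invariant under every symmetry of the relation $\perp$. Rescaling the summands of $\cE$, we see that $U$ and $U^\perp$ split according to Proposition \ref{structure}. So we may consider a single summand ${\rm pr}_*(\cR_N\otimes T)$.

Let $\hat\cO$ be the complete local ring at the support of $T$. The group $G$ acts projectively on $\Lambda\otimes\cR_N$ and $\Lambda\otimes\cR_N^*$ over $\hat\cO$, and it preserves $Z$. By (V2), the two modules of sections are $W\otimes\hat\cO$ and $W'\otimes\hat\cO$, with $W$ and $W'$ irreducible. Hence $U=W\otimes T_1$ and $U^\perp=W'\otimes T_2$, for subspaces $T_1\subset T$ and $T_2\subset T^*$. By the first claim, there are vectors of $W$ and $W'$ whose contraction at some point of $Z$ is a unit $f\in\hat\cO$. Then $T_2$ annihilates $fT_1$, which proves \eqref{perp}.

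By \eqref{trace}, the subspaces $\{\bv\ge pt\}\subset V$ and $\{\bv\ge pt'\}\subset V'$ are orthogonal. The proposition follows from \eqref{perp} and Lemma \ref{reduction}.
\endproof
\end{say}

\begin{say}{\bf Changing the weights.}

\begin{Proposition}\label{weights}
Fix $\delta>0$, and fix $j$ sufficiently large in terms of $r$. If $g$ is large in terms of $r,j,\delta$ only, then for all neutral $\mu,\mu'\in P_j$ and all $t$,
\[
\varphi(\rho+\mu,t+A)\le\varphi(\rho+\mu',t)+\delta .
\]
\end{Proposition}

\proof
Put $f(\mu,N)=\beta_t(\mu,N)/(rS_{00}^{2-2g}d_\mu d^N)$. By (V1), $f$ takes values in $[0,2]$ for large $g$. Let $N$ be random, with law proportional to $c(N)d^N$. Again by (V1), the middle term of Proposition \ref{sandwich} is $u(\mu)+o(1)$, where $u(\mu)=\mathbb E f(\mu,N)$. So we must show that $u$ is almost constant on neutral weights.

Let a point carrying $\wedge^iE$ tend to $x\in D$. Semicontinuity and the filtration in (V3) give $\beta_t(\mu,N+\epsilon_i)\le\sum_\nu\beta_t(\nu,N)$. Averaging over $x$, we obtain
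\begin{equation}\label{markov}
f(\mu,N+\epsilon_i)\le\sum_\nu Q_i(\mu,\nu)f(\nu,N).
\end{equation}
Here $Q_i$ is the Markov matrix on $P_j$ which picks $x$ uniformly and then moves to $\nu$ with probability $d_\nu/d_\mu d_i$. It does not depend on $g$.

By (V3) for $\wedge^{r-i}$, the matrix $Q_i$ preserves the measure $d_\mu^2$. It permutes the $r$ classes into which $P_j$ is divided by the action of $\mu_r$, and $Q_1$ does so cyclically. So the classes have equal mass. Let $\bar f(N)$ be the average of $f(\mu,N)$, for this measure, over the class for which $\mu\otimes\cR_N$ is neutral. Put $\bar f=2$ outside $\Z_{\ge0}^{r-1}$. By \eqref{markov}, $\bar f$ is nonincreasing in each variable.

The chain $Q_1^r$ on the neutral class is irreducible and has positive diagonal entries. Given $\delta'>0$, \eqref{markov} therefore provides a multiple $k$ of $r$, independent of $g$, such that
\[
f(\mu,N)\le\bar f(N-k\epsilon_1)+\delta'
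\]
whenever $\mu$ and $\cR_N$ are neutral. Since $j$ is large, Lemma \ref{clt} applies with $x=(d_i)$. For large $g$ it yields $u(\mu)\le\mathbb E\bar f(N)+2\delta'$ for all neutral $\mu$. But $\mathbb E\bar f(N)$ is an average of the $u(\mu)$, with positive weights depending only on $r$ and $j$. So the $u(\mu)$ differ from each other by $O(\delta')$.
\endproof
\end{say}

\begin{say}{\bf Forgetting the flags.}

\begin{Proposition}\label{forget}
Given $\delta\in(0,1)$ there is an integer $j_1=j_1(r,\delta)$ such that, for $g$ large in terms of $r$ and $\delta$ only,
\[
(1-\delta)^2\varphi_X(t)\le\varphi\big(\rho+j\Lambda_0,(j-j_1)t\big)\qquad\text{for all } j> j_1,\ t\ge0 .
\]
\end{Proposition}

\proof
We use Okounkov bodies \cite{LM09}. The projective universal bundle at $x\in D$ is stable on the stable locus of $X$ \cite{BBN09}. By the Mehta--Ramanathan theorem we can choose a flag of general complete intersections in $X$ such that all these bundles are semistable on the curve of the flag. Pull this flag back to $Y$, and complete it by a flag in the last fiber. The body of $\Lambda_0$ on $X$ is a simplex $\Sigma$. Let $\Pi$ be the body of $\rho$ on the fiber.

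The direct images of multiples of $\rho+j\Lambda_0$ on the curve are semistable, with the slopes of the corresponding multiples of $(j+r)\Lambda_0$. A nonzero section of a semistable bundle vanishes at a point to order at most the slope. Hence the body $\Delta_j$ of $\rho+j\Lambda_0$ satisfies
\[
\Delta_j\subset(j+r)\Sigma\times\Pi .
\]
By (V1), as $g\to\infty$ the ratio of the volumes of these two bodies tends to the limiting ratio of quantum to classical dimensions, namely
\[
\prod_{\alpha>0}\Big(\frac{\sin\vartheta_\alpha}{\vartheta_\alpha}\Big)^{r^2},\qquad\vartheta_\alpha=\frac{\pi\,{\rm ht}(\alpha)}{j+r}.
\]
Choose $j_1$ so that this exceeds $1-\delta^2$, and take $g$ large. Over a subset of $\Pi$ of relative measure at least $1-\delta$, the slices of $\Delta_{j_1}$ then fill a proportion at least $1-\delta$ of $(j_1+r)\Sigma$.

Assume $\varphi_X(t)>0$. Let $\Sigma_t\subset\Sigma$ be the body of the sections of $k\Lambda_0$ with $v\ge kt$. It fills a proportion $\varphi_X(t)$ of $\Sigma$. The body of the sections of $k(\rho+j\Lambda_0)$ with $\bv\ge k(j-j_1)t$ contains
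\[
\Delta_{j_1}+\big((j-j_1)\Sigma_t\times\{0\}\big).
\]
By the Brunn--Minkowski inequality, its slices over the above subset of $\Pi$ fill a proportion at least $\min(1-\delta,\varphi_X(t))$ of $(j+r)\Sigma$. The result follows by integration.
\endproof
\end{say}

\begin{say}{\bf K-stability.}
We can now prove Theorem \ref{main}, in a more precise form.

\begin{thm}\label{inside}
Let $r\ge2$ and $\varepsilon>0$. There is $g_0(r,\varepsilon)$ such that the following holds for every smooth complex projective curve $C$ of genus $g\ge g_0(r,\varepsilon)$ and every line bundle $L$ on it. Each $G$-invariant prime divisor over $X=\SU_C(r,L)$, with valuation $v$, satisfies
\[
S(v)\le\Big(\frac r{r+1}+\varepsilon\Big)A_X(v).
\]
In particular, $X$ is K-stable when $g$ is large in terms of $r$.
\end{thm}

\proof
Fix a small $\delta>0$ and take $j_1$ from Proposition \ref{forget}. Let $q$ be a large multiple of $r$, and put $j=q(r+1)-r$ and $c=j-j_1$. The line bundles
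\[
\mu=j\Lambda_0,\qquad \mu'=(q-1)\rho+q\Lambda
\]
are neutral of level $j$, and $\rho+\mu'=q(\rho+\Lambda)$. For $g$ large in terms of $r,\delta,q$, Propositions \ref{forget} and \ref{weights} give
\[
(1-\delta)^2\varphi_X(t)\le\varphi\Big(\rho+\Lambda,\frac{ct-A}q\Big)+\delta .
\]
Since $c-1>q$, Proposition \ref{levelone} shows that $\varphi_X(A)\le2\delta$. By log-concavity, $\varphi_X(t)\le(2\delta)^{t/A}$ for $t\ge A$, so $\int_A^\infty\varphi_X\le2\delta A$. Integrating over $[0,A]$ and using Proposition \ref{levelone} again, we get
\[
\frac{S(v)}{2r}\le\frac A{(1-\delta)^2}\Big(\frac1c+\frac q{2c}+\delta\Big)+2\delta A .
\]
As $q\to\infty$ we have $q/c\to1/(r+1)$. Choosing first $\delta$ and then $q$ gives the stated inequality.

Take $\varepsilon<1/(r+1)$. Then $S(v)<A_X(v)$ for every $G$-invariant prime divisor over the klt Fano variety $X$. By \cite[Corollary 4.14]{Zh21}, this implies that $X$ is K-polystable. The automorphism group of $X$ is finite for $g\ge3$ \cite{KP95}, so $X$ is K-stable.
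\endproof
\end{say}

\end{document}
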